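\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\X}{\mathbf X}
\newcommand{\cc}{\mathsf c}
\newcommand{\T}{\mathsf T}
\newcommand{\V}{\mathsf V}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\TSP}{\operatorname{TSP}}
\newcommand{\MST}{\operatorname{MST}}
\newcommand{\diam}{\operatorname{diam}}
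\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Pr}{\mathbb P}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\subset}{\subseteq}

\title{Planar lamplighter has a critical snowflake in $L_q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $2<q<\infty$ and $0<\theta\le 1/2$, we find the order of the $L_q$ distortion of the $\theta$-snowflake of the lamplighter group over the $n$-by-$n$ torus. It is $(\log n)^\theta$, except at $\theta=1/q$, where it drops to $(\log n/\log\log n)^\theta$. No UMD space improves on the latter rate, and the lamplighter group over $\Z^2$ has no quasisymmetric embedding into a superreflexive Banach space or a CAT(0) space.
\end{abstract}

\maketitle

\section{Introduction}

We determine the distortion of the snowflakes of planar lamplighter groups in $L_q$ for $q>2$. Throughout, $d$ is the standard word metric; the remaining terminology is recalled in Section~\ref{sec:notation}.

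\begin{theorem}\label{thm:main}
Let $2<q<\infty$ and $0<\theta\le 1/2$. For every integer $n\ge 3$,
\[
\cc_q\big(\Z_2\wr\Z_n^2,d^\theta\big)\asymp_{q,\theta}
\begin{cases}
(\log n)^\theta&\text{if }\theta\ne 1/q,\\[4pt]
\Big(\dfrac{\log n}{\log\log n}\Big)^{\theta}&\text{if }\theta=1/q.
\end{cases}
\]
The same holds for the zero section $(\Z_2\wr\Z_n^2)_0$.
\end{theorem}

Antonelli, Caputo, Cavallucci, Nalon, Naor and Wald~\cite[Theorem~1.1]{ACCNNW} proved that $\cc_2(\Z_2\wr\Z_n^2,d^{1/2})\asymp\sqrt{\log n}$. It follows that $\Z_2\wr\Z^2$ does not embed bi-Lipschitzly into $L_1$, which settled a problem of Naor and Peres~\cite{NP11}. In~\cite[Section~1.2]{ACCNNW} they deduced that
\begin{equation}\label{eq:known}
\forall\, 1\le q\le 2,\qquad \cc_q\big((\Z_2\wr\Z_n^2)_0,d^{1/q}\big)\asymp(\log n)^{1/q},
\end{equation}
and for $q>2$ they left open both the validity of~\eqref{eq:known} and whether its left hand side is bounded in $n$. By Theorem~\ref{thm:main}, for every $q>2$ this distortion is unbounded, but formula~\eqref{eq:known} is false.

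Since every $L_q$ contains $\ell_2$ isometrically, the case $\theta=1/2$ of Theorem~\ref{thm:main} strengthens the lower bound of~\cite[Theorem~1.1]{ACCNNW}. The range of $\theta$ is the entire range in which a logarithmic answer is possible: if $\theta>1/2$, then Hamming cubes force distortion $\gtrsim_q n^{\theta-1/2}$ (see~\cite{GRR} and~\cite[Section~6]{ACCNNW}).

The lower bound at $\theta=1/q$ holds for a much larger class of targets.

\begin{theorem}\label{thm:UMD}
If $\X$ is a Banach space with UMD constant $\beta$, then for every $0<\theta\le 1$ and $n\ge3$,
\[
\cc_\X\big((\Z_2\wr\Z_n^2)_0,d^\theta\big)\gtrsim\frac1{\beta^4}\Big(\frac{\log n}{\log\log n}\Big)^\theta.
\]
\end{theorem}

For each $\theta<1/2$ the dependence on $n$ is optimal, as $\X=L_{1/\theta}$ shows. The qualitative part of~\cite[Theorem~1.1]{ACCNNW} extends further still.

\begin{theorem}\label{thm:qs}
The zero section $(\Z_2\wr\Z^2)_0$ has no quasisymmetric embedding into a superreflexive Banach space or into a CAT(0) space. In particular, none of its snowflakes embeds bi-Lipschitzly into such a space.
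\end{theorem}

Question~1.7 of~\cite{ACCNNW} asks about the special case of snowflakes in Hilbert space.

\subsection{On the proof of Theorem~\ref{thm:main}}
The upper bound $(\log n)^\theta$ is known. It follows from the estimate $\cc_1(\Z_2\wr\Z_n^2)\lesssim\log n$ of~\cite[Corollary~8]{BMSZ}, because for $\theta\le1/2$ the $\theta$-snowflake of $L_1$ embeds isometrically into $\ell_2$~\cite{Sch38}. Three statements remain, and their proofs are independent of each other.

The lower bound at $\theta=1/q$ is a case of Theorem~\ref{thm:UMD}, which is proved in Section~\ref{sec:tree} together with Theorem~\ref{thm:qs}. We use rows of lamps indexed by a binary tree. The rows along a branch have one short common tour, whereas each row hanging off that branch must be paid for separately. This is a variant of the configuration that Alon and Azar~\cite{AA93} devised for the online Steiner tree problem.

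The main step is the matching embedding, in Section~\ref{sec:upper}. The standard embedding approximates the cost of visiting a set $C$ by the total side length of the dyadic squares that $C$ meets, and it overcharges a straight segment by a factor of $\log n$. We would like to use only the scales $1,\lambda,\lambda^2,\ldots$, with $\lambda$ a small power of $\log n$, and to account for the skipped scales by counting rectangles of eccentricity $\lambda$ in place of squares. This is affordable only if a segment is charged just for the rectangles that are nearly parallel to it. To arrange that, we string the rectangles along random Lipschitz graphs, and we discount every graph on which few rectangles meet $C$. Such a discount is a superlinear operation, and this is where $q>2$ is used. A projection argument in the spirit of Besicovitch shows that for every $C$ enough graphs escape the discount. Jones' traveling salesman theorem~\cite{Jon90} reduces the Lipschitz estimate to nearly straight sets.

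Section~\ref{sec:noncritical} shows that nothing can be gained when $\theta\neq 1/q$. We start from a variant of the quadratic cross inequality of~\cite[Proposition~1.4]{ACCNNW}, whose crosses come in turn from~\cite{GO}, and transfer it to $L_q$ on a large $\ell_1$-sum of lamplighters. Such sums play a related role in~\cite{AKR}, and the competition between the exponents $2$ and $q$ that appears here also underlies the $X_p$ inequalities of~\cite{NS16}.

\subsection{Further remarks and a question}
There is no exceptional exponent when $1\le q\le 2$: the $L_q$ distortion of $d^\theta$ has order $(\log n)^\theta$ for all $0<\theta\le 1/q$. For the lower bound, embed the $q/2$-snowflake of $L_q$ into $\ell_2\subset L_r$, where $r>2$ and $1/r\ne\theta q/2$, and apply Theorem~\ref{thm:main}. For the upper bound, combine~\cite{BMSZ} with the isometric embedding of the $\theta$-snowflake of $L_1$ into $L_q$~\cite{BDCK}.

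We have not optimized the dependence on $q$ and $\theta$ in Theorem~\ref{thm:main}. Also, the proof of Theorem~\ref{thm:qs} relies on uniform convexity, so it does not answer the following question.

\begin{question}
Does some snowflake of $\Z_2\wr\Z^2$ embed bi-Lipschitzly into a Banach space of nontrivial type?
\end{question}

\section{Notation and terminology}\label{sec:notation}

The symbols $\lesssim,\gtrsim,\asymp,O(\cdot)$ hide positive constants, which are universal unless a subscript or the text indicates otherwise. The distortion $\cc_\X(\mathcal M,\rho)$ is the infimum of those $D$ for which some $f:\mathcal M\to\X$ satisfies $\rho(x,y)\le\|f(x)-f(y)\|\le D\rho(x,y)$ for all $x,y$, and $\cc_q=\cc_{L_q}$. The $\theta$-snowflake of $(\mathcal M,\rho)$ is $(\mathcal M,\rho^\theta)$. An injection $F:\mathcal M\to Y$ is quasisymmetric if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
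\[
d_Y(F(x),F(y))\le\eta\Big(\frac{\rho(x,y)}{\rho(x,z)}\Big)d_Y(F(x),F(z))\qquad\text{whenever }x\ne z.
\]
A bi-Lipschitz embedding of a snowflake is quasisymmetric.

For $G=\Z^2$ or $G=\Z_n^2$, the elements of $\Z_2\wr G$ are pairs $(A,x)$ with $A\subset G$ finite and $x\in G$. Those with $x=0$ form the zero section $(\Z_2\wr G)_0$. The word metric is
\[
d\big((A,x),(B,y)\big)=|A\triangle B|+\TSP(A\triangle B;x,y),
\]
where $\TSP(C;x,y)$ is the least length of a walk in $G$ from $x$ to $y$ that visits all of $C$. For finite $A\subset\Z^2$ write $\T(A)=d((A,0),(\emptyset,0))$. The function $\T$ is monotone and subadditive, and
\begin{equation}\label{eq:nn}
\T(A)\ge\sum_{z\in A}\operatorname{dist}(z,A\setminus\{z\})\qquad\text{if }|A|\ge2.
\end{equation}
Reduction modulo $n$ is isometric on $\Z^2\cap[-n/4,n/4]^2$, so the configurations supported in this square form a subset of both zero sections, with the same metric. All our lower bounds concern this subset.

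For finite $C\subset\R^2$, let $\MST(C)$ be the least Euclidean length of a spanning tree on $C$, with $\MST(\emptyset)=0$.

The UMD constant of $\X$ is the least $\beta$ such that changing the signs of the differences of an $\X$-valued martingale multiplies its $L_2$ norm by at most $\beta$. It is finite for $L_q$ when $1<q<\infty$. We will use Bourgain's vector-valued Stein inequality~\cite[Theorem~4.2.23]{HNVW}: if $E_1,\ldots,E_k$ are conditional expectations onto nested $\sigma$-algebras and $\e_1,\ldots,\e_k$ are independent random signs, then all $f_1,\ldots,f_k\in L_2(\X)$ satisfy
\begin{equation}\label{eq:stein}
\E_\e\Big\|\sum_j\e_jE_jf_j\Big\|_{L_2(\X)}^2\le\beta^2\,\E_\e\Big\|\sum_j\e_jf_j\Big\|_{L_2(\X)}^2.
\end{equation}

\section{Proof of Theorems~\ref{thm:UMD} and~\ref{thm:qs}}\label{sec:tree}

Fix $k\in\N$ and let $\mathcal T=\bigcup_{j=1}^k\{-1,1\}^j$. For $\sigma\in\{-1,1\}^k$ put
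\[
\sigma|j=(\sigma_1,\ldots,\sigma_j)\qquad\text{and}\qquad\sigma^j=(\sigma_1,\ldots,\sigma_{j-1},-\sigma_j).
\]
We call $B_\sigma=\{\sigma|1,\ldots,\sigma|k\}$ a branch.

\begin{lemma}\label{lem:rows}
Let $N=(k+2)^k$. There are pairwise disjoint nonempty sets $U_t\subset\Z^2\cap[-N,N]^2$, $t\in\mathcal T$, such that for all $\sigma\in\{-1,1\}^k$ and $J\subset\{1,\ldots,k\}$,
\[
\T\Big(\bigcup_{j=1}^kU_{\sigma|j}\Big)\le10N\qquad\text{and}\qquad\T\Big(\bigcup_{j\in J}U_{\sigma^j}\Big)\ge|J|N.
\]
\end{lemma}

\begin{proof}
Write $L=k+2$. For $t\in\{-1,1\}^j$ define
\[
y_t=\sum_{i=1}^jt_iL^{k-i},\qquad U_t=\big\{(lL^{k-j},y_t):\ l=0,\ldots,L^j-1\big\}.
\]
The heights $y_t$ are distinct because $L\ge3$, and $|y_{\sigma|j}-y_\sigma|\le2L^{k-j-1}$. To visit the rows of a branch, walk along the horizontal line at height $y_\sigma$, make a vertical detour to each lamp, and return to the origin. This takes at most $4N+\sum_j4L^jL^{k-j-1}\le8N$ steps, and there are at most $2N$ lamps.

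If $j<i$, then $\sigma^j$ and $\sigma^i$ first differ in coordinate $j$, so $|y_{\sigma^j}-y_{\sigma^i}|\ge2L^{k-j}(1-\frac1{L-1})\ge L^{k-j}$. Hence each of the $L^j$ points of $U_{\sigma^j}$ is at distance at least $L^{k-j}$ from all other points of $\bigcup_iU_{\sigma^i}$. Now use~\eqref{eq:nn}.
\end{proof}

Given a map $F$ on the zero section, we study $f(x)=F(\bigcup_{t\in\supp x}U_t,0)$, where $x\in\Z_2^{\mathcal T}$ is uniformly distributed. For $B\subset\mathcal T$ and a function $g$ on $\Z_2^{\mathcal T}$ let $\tau_Bg(x)=g(x+\1_B)$, and let $\tau_t=\tau_{\{t\}}$.

\begin{proof}[Proof of Theorem~\ref{thm:UMD}]
We may assume that $n$ is large. Take the largest $k$ with $4N\le n$, so $k\asymp\log n/\log\log n$. Suppose that $F$ satisfies $d^\theta\le\|F(\cdot)-F(\cdot)\|\le Dd^\theta$. The norms below are those of $L_2(\Z_2^{\mathcal T};\X)$. Let $E_t=(I+\tau_t)/2$ and $E_B=\prod_{t\in B}E_t$; these are commuting conditional expectations. Put $A_\sigma=\{\sigma^1,\ldots,\sigma^k\}$ and $R=D(10N)^\theta$. By Lemma~\ref{lem:rows}, every $\sigma$ satisfies
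\begin{equation}\label{eq:umd-input}
\|f-E_{B_\sigma}f\|\le R\qquad\text{and}\qquad\|f-\tau_{A_\sigma}f\|\ge(kN)^\theta.
\end{equation}

For $t\in\mathcal T$ let $f_t=(I-E_t)\prod_{t'}E_{t'}f$, where $t'\in\mathcal T$ ranges over the proper initial segments of $t$. Telescoping gives
\[
f-E_{B_\sigma}f=\sum_{j=1}^kf_{\sigma|j},\qquad E_{B_\sigma}f-E_{A_\sigma\cup B_\sigma}f=\sum_{j=1}^kE_{B_\sigma\cup\{\sigma^1,\ldots,\sigma^{j-1}\}}f_{\sigma^j}.
\]
For fixed $\sigma$, both are sums of martingale differences, listed in reverse order. The UMD property and~\eqref{eq:stein} therefore imply
\begin{equation}\label{eq:umd-two}
\E_\e\Big\|\sum_j\e_jf_{\sigma|j}\Big\|^2\le\beta^2R^2,\qquad\|E_{B_\sigma}f-E_{A_\sigma\cup B_\sigma}f\|^2\le\beta^4\E_\e\Big\|\sum_j\e_jf_{\sigma^j}\Big\|^2.
\end{equation}

Now let $\sigma$ be uniformly random. We compare the two random sums by the usual argument for decoupling tangent martingales (see~\cite[Chapter~4]{HNVW}). Write $f_{\sigma|j}=u_j+\sigma_jv_j$ and $f_{\sigma^j}=u_j-\sigma_jv_j$, where $u_j,v_j$ depend on $\sigma$ only through $\sigma_1,\ldots,\sigma_{j-1}$. Then $\e_1u_1,\e_1\sigma_1v_1,\e_2u_2,\e_2\sigma_2v_2,\ldots$ are martingale differences for the filtration generated by $\e_1,\sigma_1,\e_2,\sigma_2,\ldots$. Changing every second sign yields
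\[
\E_{\sigma,\e}\Big\|\sum_j\e_jf_{\sigma^j}\Big\|^2\le\beta^2\E_{\sigma,\e}\Big\|\sum_j\e_jf_{\sigma|j}\Big\|^2.
\]
Together with~\eqref{eq:umd-input} and~\eqref{eq:umd-two}, this shows that $\|f-E_{A_\sigma\cup B_\sigma}f\|\le(1+\beta^4)R$ for some $\sigma$. Since $\tau_{A_\sigma}$ fixes $E_{A_\sigma\cup B_\sigma}f$, we get $(kN)^\theta\le4\beta^4R$, that is, $D\ge(k/10)^\theta/(4\beta^4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qs}]
We need only the following property of the target $Y$: there are $r\ge2$, $0<\kappa\le1$ and a symmetric map $\fm:Y\times Y\to Y$ such that all $a,b,a',b',z\in Y$ satisfy
\begin{align}
d_Y\big(\fm(a,b),\fm(a',b')\big)^r&\le\tfrac12d_Y(a,a')^r+\tfrac12d_Y(b,b')^r,\label{eq:busemann}\\
d_Y\big(z,\fm(a,b)\big)^r+\kappa d_Y(a,b)^r&\le\tfrac12d_Y(z,a)^r+\tfrac12d_Y(z,b)^r.\label{eq:convex}
\end{align}
Midpoints in a CAT(0) space have this property with $r=2$ and $\kappa=1/4$~\cite{BH}. So does $\fm(a,b)=(a+b)/2$ in a superreflexive space, for some $r,\kappa$, after Pisier's renorming~\cite{Pis75} (see also~\cite{BCL}). Renorming does not affect quasisymmetry.

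Suppose that $F:(\Z_2\wr\Z^2)_0\to Y$ is quasisymmetric, and let $k$ be large. For $g,h:\Z_2^{\mathcal T}\to Y$ write $\varrho(g,h)=(\E\, d_Y(g(x),h(x))^r)^{1/r}$. Let $R>0$ be the maximum of $\varrho(f,\tau_Bf)$ over all subsets $B$ of branches. Define $P_tg=\fm(g,\tau_tg)$. The map $P_t$ commutes with every $\tau_B$, its values are $\tau_t$-invariant, and it is $1$-Lipschitz for $\varrho$ by~\eqref{eq:busemann}.

Set $g_0=f$. Given $\sigma_1,\ldots,\sigma_{j-1}$ and $g_{j-1}$, choose $\sigma_j$ so that
\[
\delta_j:=\varrho(g_{j-1},\tau_{\sigma|j}g_{j-1})\ge\varrho(g_{j-1},\tau_{\sigma^j}g_{j-1}),
\]
and set $g_j=P_{\sigma|j}g_{j-1}$. By the properties of $P_t$, for each $j$ we have $\tau_{\sigma|j}g_k=g_k$ and $\varrho(g_k,\tau_{\sigma^j}g_k)\le\delta_j$. The first of these facts and~\eqref{eq:convex} give $\varrho(g_k,g_j)^r+\kappa\delta_j^r\le\varrho(g_k,g_{j-1})^r$. Also, \eqref{eq:convex} and induction on $j$ show that $\varrho(h,g_j)\le\max_{B\subset B_\sigma}\varrho(h,\tau_Bf)$ for every $h$. Consequently,
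\[
\kappa\sum_{j=1}^k\delta_j^r\le\varrho(g_k,f)^r\le R^r.
\]
Thus at least $k/2$ indices satisfy $\delta_j\le R(\kappa k/2)^{-1/r}$. Let $J$ consist of $\lfloor(\kappa k/2)^{1/r}\rfloor$ of them, and let $A=\{\sigma^j:j\in J\}$. Then
\[
\varrho(f,\tau_Af)\le2\varrho(f,g_k)+\sum_{j\in J}\delta_j\le3R.
\]
On the other hand, Lemma~\ref{lem:rows} and quasisymmetry, applied at every $x$, give $R\le\eta(10/|J|)\varrho(f,\tau_Af)$. Hence $\eta(10/|J|)\ge1/3$, which fails for large $k$.
\end{proof}

\section{Proof of the upper bound in Theorem~\ref{thm:main} when $\theta=1/q$}\label{sec:upper}

In this section $p=q/2>1$, and implicit constants depend only on $q$. Fix an integer $a\ge2$ with $(a-1)(p-1)\ge2$. For a parameter $s\in\N$, to be chosen at the end, set
\[
\lambda=2^s,\qquad M=\lambda^a,\qquad w=32M,\qquad H=Mw,\qquad\Psi(x)=x\min\{1,x/M\}^{p-1}.
\]
The function $\Psi$ is increasing on $[0,\infty)$, and
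\begin{equation}\label{eq:Psi}
\Psi(x)\le x,\qquad\Psi(2x)\le2^p\Psi(x),\qquad\Psi(\lambda)\le1/\lambda.
\end{equation}
Let $\DD_j$ be the partition of $\R^2$ into half-open dyadic squares $Q$ of side $\ell(Q)=2^j$. Let $Q_j(z)$ be the member of $\DD_j$ that contains $z$, and let $N_j(C)$ be the number of members that meet $C$. The sets $C$ below are finite.

\subsection{Counting cells along random graphs}
Put $R_i=2^{H-iw}$ for $0\le i\le M$, and $\delta=1/(\lambda\sqrt M)$. Let $\omega$ be uniform on $[-2,2]$ and let $\xi_1,\ldots,\xi_M$ be uniform on $[-\delta,\delta]$, all independent. Define continuous piecewise affine functions $g_i:\R\to\R$ with $g_i(0)=0$ through their right derivatives:
\begin{equation}\label{eq:g}
g_0'=\omega,\qquad g_i'(t)=g_{i-1}'(t)+(-1)^{\lfloor t/R_i\rfloor}\xi_i\1_{\{|g_{i-1}'(t)-\omega|\le1/\lambda\}}.
\end{equation}
Then $g_i$ is affine on each dyadic interval of length $R_i$. Since $2R_i$ divides $R_{i-1}$, the function $g_i-g_{i-1}$ vanishes on $2R_i\Z$, and so $|g_i-g_{i-1}|\le\delta R_i$. Therefore $g=g_M$ satisfies
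\begin{equation}\label{eq:gprops}
|g'-\omega|\le2/\lambda\qquad\text{and}\qquad|g-g_i|\le R_{i+1}\quad\text{for }0\le i<M.
\end{equation}

Let $h(z)=z_2-g(z_1)$, which is $4$-Lipschitz. A \emph{strip} is a set $S=\{z\in Q:\ b\le h(z)<b+1\}$ with $Q\in\DD_H$ and $b\in\Z$. Its \emph{cells} are its intersections with the slabs $\{l\lambda\le z_1<(l+1)\lambda\}$, $l\in\Z$. Let $t_S(C)$ be the number of cells of $S$ that meet $C$, and define
\[
\Phi_1(C)=\lambda\,\E\sum_S\Psi\big(\lambda t_S(C)\big).
\]
Interchanging the two coordinates gives strips and cells of a second \emph{orientation}, and a functional $\Phi_2$. Set $\Phi=\Phi_1+\Phi_2$. For integers $j\ge0$ let
\[
\Theta_j(C)=\frac{2^j}sN_j(C)+\1_{\{s\mid j\}}2^j\Phi(2^{-j}C).
\]
These functionals are monotone in $C$, and $\Phi$ is additive over the squares of $\DD_H$. A unit square always meets $O(1)$ cells. Hence~\eqref{eq:Psi} gives
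\begin{gather}
\Phi(C\cup C')\lesssim\Phi(C)+\Phi(C'),\qquad\Theta_j(C\cup C')\lesssim\Theta_j(C)+\Theta_j(C'),\qquad\Phi(C)\lesssim\lambda^2N_0(C),\label{eq:basic}\\
\diam C\le2^{j+1}\quad\Longrightarrow\quad\Theta_j(C)\lesssim\big(s^{-1}+\1_{\{s\mid j\}}\big)2^j.\label{eq:small}
\end{gather}
The embedding rests on the following two estimates.

\begin{proposition}\label{prop:upper}
If $C\subset\Z^2$ and $L\ge\max\{1,\MST(C)\}$, then
\[
\sum_{1\le 2^j\le L}\Theta_j(C)\lesssim\Big(\frac{\log L}s+M^8\Big)L.
\]
\end{proposition}

\begin{proposition}\label{prop:lower}
If $C\subset\Z^2$ and $\Delta\ge\max\{1,\diam C\}$, then
\[
\MST(C)\lesssim M^3\Delta+\sum_{1\le 2^j\le\Delta}\Theta_j(C).
\]
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:upper}}
Call $C$ \emph{flat} if there is an orthonormal basis $v,v^\perp$ of $\R^2$ such that $|\langle z-z',v^\perp\rangle|\le2+|z-z'|/\lambda$ for all $z,z'\in C$.

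\begin{lemma}\label{lem:flat}
Let $C$ be a flat subset of a square in $\DD_j$, where $j\ge0$. Then $N_0(C)\lesssim2^j$. If $j=H$, then $\Phi(C)\lesssim2^H$.
\end{lemma}

\begin{proof}
Since $\lambda\ge2$, all $z,z'\in C$ satisfy $|z-z'|\le2|\langle z-z',v\rangle|+4$. Slicing perpendicularly to $v$, we see that for $1\le r\le2^j$ the set $C$ is a union of $O(2^j/r)$ pieces of diameter $O(r)$. Taking $r=1$ gives the first claim.

Let $j=H$. By symmetry it suffices to bound $\Phi_1$. With $\alpha=v_2-\omega v_1$, flatness and~\eqref{eq:gprops} provide a universal constant $c\ge1$ such that
\begin{equation}\label{eq:hflat}
\forall z,z'\in C,\qquad\big|h(z)-h(z')-\alpha\langle z-z',v\rangle\big|\le c\Big(1+\frac{|\langle z-z',v\rangle|}\lambda\Big).
\end{equation}
If $|\alpha|\ge2c/\lambda$, then by~\eqref{eq:hflat} the part of $C$ in any one strip has diameter $O(\lambda)$, so $t_S(C)\lesssim1$. As $C$ meets $O(2^H)$ strips, $\sum_S\Psi(\lambda t_S(C))\lesssim2^H\Psi(\lambda)\le2^H/\lambda$.

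If $|\alpha|<2c/\lambda$, use the pieces with $r=\lambda$. By~\eqref{eq:hflat}, $h$ varies by $O(1)$ on each piece, so each piece meets $O(1)$ cells. Thus $\sum_S\Psi(\lambda t_S(C))\le\lambda\sum_St_S(C)\lesssim2^H$. This case has probability $O(1/\lambda)$: if $|v_1|\ge1/4$, then $\alpha$ has density at most $1$, and otherwise $|\alpha|>1/3$. The two cases together give $\Phi_1(C)\lesssim2^H$.
\end{proof}

We now prove the proposition, assuming as we may that $C\ne\emptyset$. Let $\gamma$ be a minimal spanning tree of $C$, drawn with straight edges, with a segment of length $L$ attached. It is connected, its length is at most $2L$, and its diameter is at least $L$. In particular,
\begin{equation}\label{eq:count}
2^jN_j(C)\lesssim L\qquad\text{whenever }2^j\le L.
\end{equation}
For a dyadic square $Q$, let $3Q$ be the concentric closed square of three times its side. Let $\beta(Q)$ be the least number such that $\gamma\cap3Q$ lies within distance $\beta(Q)\ell(Q)$ of some line $\Lambda_Q$. Jones' theorem~\cite{Jon90} states that $\sum_Q\beta(Q)^2\ell(Q)\lesssim\operatorname{length}(\gamma)$. Put $\e=c_0/(\lambda H)$ for a small universal $c_0>0$, and call $Q$ \emph{bent} if $\beta(Q)>\e$. Then
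\begin{equation}\label{eq:jones}
\sum_{Q\text{ bent}}\ell(Q)\lesssim\lambda^2H^2L.
\end{equation}

Fix $j\ge 0$ with $2^{j+H}\le L$. For a dyadic square $Q$ with $2^j\le\ell(Q)\le2^{j+H}$, let $C_Q$ consist of the points of $C\cap Q$ that lie in no bent square with side in $[2^j,\ell(Q)]$. We claim that $2^{-j}C_Q$ is flat.

Observe that if $Q'$ is not bent, then any two points of $\gamma\cap3Q'$ at distance at least $\ell(Q')/4$ span a direction within angle $O(\e)$ of $\Lambda_{Q'}$. Take $z\in C_Q$, and a dyadic square $Q'\subsetneq Q$ of side at least $2^j$ that contains $z$. Since $\gamma$ is connected and $\diam\gamma\ge L$, it has a point at distance exactly $\ell(Q')/2$ from $z$. So the lines of $Q'$ and of its parent make an angle $O(\e)$. Iterating, the angle between $\Lambda_{Q'}$ and $\Lambda_Q$ is $O(H\e)$. Now let $z'\in C_Q$. If $\|z-z'\|_\infty>2^j$, apply the observation to the smallest dyadic square that contains $z$ and has side at least $\|z-z'\|_\infty$. It follows that $z-z'$ makes an angle $O(H\e)\le1/\lambda$ with $\Lambda_Q$. Otherwise $|z-z'|\le2^{j+1}$. This proves the claim.

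Suppose that $z\in C$ lies in no $C_Q$ with $Q\in\DD_{j+H}$, and consider the smallest bent square that contains $z$ and has side in $[2^j,2^{j+H}]$. Either it has side $2^j$, or $z\in C_{Q'}$ for one of its four children $Q'$. Apply the second part of Lemma~\ref{lem:flat} to the sets $2^{-j}C_Q$ with $Q\in\DD_{j+H}$. For the remaining points, use its first part and the last estimate in~\eqref{eq:basic}. We obtain
\[
2^j\Phi(2^{-j}C)\lesssim2^{j+H}N_{j+H}(C)+\lambda^2\sum_{\substack{Q\text{ bent}\\2^j\le\ell(Q)\le2^{j+H}}}\ell(Q).
\]
Sum this over the multiples $j$ of $s$ with $2^{j+H}\le L$. Each bent square occurs at most $H+1$ times, so by~\eqref{eq:count} and~\eqref{eq:jones} the total is $O(s^{-1}\log L+\lambda^4H^3)L$.

There are at most $H$ indices with $2^j\le L<2^{j+H}$, and each has $2^j\Phi(2^{-j}C)\lesssim\lambda^2L$ by~\eqref{eq:basic} and~\eqref{eq:count}. Finally, the terms $2^jN_j(C)/s$ add up to $O(1+s^{-1}\log L)L$. As $\lambda^4H^3\lesssim M^8$, the proof is complete.\qed

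\subsection{Proof of Proposition~\ref{prop:lower}}
The next lemma is a form of the Besicovitch alternative; see~\cite{MO18} and~\cite[Lemma~4.3]{CDOV} for related quantitative versions. Write $W_j=\{z\in\R^2:\ |z_2|\le|z_1|\le2^j\}$.

\begin{lemma}\label{lem:directions}
Let $\mu$ be a finitely supported measure on $\R^2$ with $\sum_{j=1}^w2^{-j}\mu(W_j)\ge w/4$. Let $G$ be the set of $\sigma\in[-1,1]$ such that $\mu\{z:|z_2-\sigma z_1|<r\}>Mr$ for some $r\ge1$. Then the Lebesgue measure of $G$ satisfies $|G|\ge1/(80M)$.
\end{lemma}

\begin{proof}
The set $G$ is relatively open, and we may assume that $G\ne[-1,1]$. For $z\in W_w$ let $\rho(z)=\max\{1,|z_1|\}$ and $J_z=\{\sigma\in[-1,1]:|z_2-\sigma z_1|<1\}$. Then $1/\rho(z)\le|J_z|\le2/\rho(z)$, and so
\[
\frac w4\le\sum_{j=1}^w2^{-j}\mu(W_j)\le2\int_{W_w}\frac{\ud\mu(z)}{\rho(z)}\le2\int_{W_w}|J_z|\ud\mu(z).
\]
By Fubini and the definition of $G$ with $r=1$, we have $\int_{W_w}|J_z\setminus G|\ud\mu(z)\le2M$.

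Let $I$ be a component of $G$. It has an endpoint $\sigma_0\in[-1,1]\setminus G$. Fix $1\le j\le w$, and consider the points $z\in W_w$ with $2^{j-1}\le\rho(z)\le2^j$ and $J_z\cap I\neq\emptyset$. They satisfy $|z_2-\sigma_0z_1|<1+2^j|I|$, so their total mass is at most $M(1+2^j|I|)$. Each of them has $|J_z\cap I|\le\min\{|I|,2^{2-j}\}$. Hence they contribute at most $5M|I|$ to $\int_{W_w}|J_z\cap I|\ud\mu(z)$. Summing over $j$ and $I$ gives $w/4\le4M+10wM|G|$. Since $4M=w/8$, the lemma follows.
\end{proof}

Lemma~\ref{lem:directions} alone would let a straight strip collect mass of order $M$ with probability of order $1/M$. A graph~\eqref{eq:g} tries $M$ different slopes at $M$ different scales, and this raises the probability to order $1/\lambda$.

\begin{lemma}\label{lem:mass}
Let $\nu$ be a measure on $C$ that gives mass $O(\lambda)$ to every cell, in both orientations and for every realization of $g$. Then
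\begin{equation}\label{eq:mass1}
\nu(C)\lesssim\Phi(C)+\frac1H\sum_{j=1}^H2^jN_j(C).
\end{equation}
If $\diam C\le2^H$, then also
\begin{equation}\label{eq:mass2}
\nu(C)\lesssim\Phi(C)+M(1+\diam C).
\end{equation}
\end{lemma}

\begin{proof}
Call a strip $S$ \emph{heavy} if $\nu(S)\ge M/16$. In that case $\nu(S)\lesssim\Psi(\nu(S))\lesssim\Psi(\lambda t_S(C))$. So, in each orientation,
\begin{equation}\label{eq:heavy}
\lambda\,\E\sum_{S\text{ heavy}}\nu(S)\lesssim\Phi(C).
\end{equation}
If $\diam C\le2^H$, then $C$ meets $O(1+\diam C)$ strips, and~\eqref{eq:mass2} follows.

A \emph{rich run} is a finite family of strips in one square of $\DD_H$, with consecutive indices $b$, whose average mass exceeds $M/8$. Heavy strips carry at least half of the mass of a rich run. A finite family of intervals has a subfamily with the same union that covers no point more than twice. Thus the union of all rich runs has mass at most $4\sum_{S\text{ heavy}}\nu(S)$.

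Call an atom $z$ of $\nu$ \emph{thick} if $\sum_{j=1}^H2^j/\nu(Q_j(z))\le H$. Since $\int\nu(Q_j(z))^{-1}\ud\nu(z)\le N_j(C)$, Markov's inequality bounds the mass of the other atoms by the last term in~\eqref{eq:mass1}. In view of~\eqref{eq:heavy}, it remains to prove that for each thick $z$ there is an orientation in which
\begin{equation}\label{eq:goal}
\Pr[z\text{ lies in a rich run}]\gtrsim1/\lambda.
\end{equation}

Fix a thick $z$. Split $\{1,\ldots,H\}$ into the $M$ blocks $\{j:R_{i+1}<2^j\le R_i\}$, $0\le i<M$, each of size $w$. On at least half of the blocks we have $\sum_j2^j/\nu(Q_j(z))\le2w$, and hence $\sum_j2^{-j}\nu(Q_j(z))\ge w/2$ by Cauchy--Schwarz. Let $Q^i$ be the dyadic square of side $R_i$ that contains $z$, and define
\[
\mu_i(E)=R_{i+1}^{-1}\,\nu\big(Q^i\cap(z+R_{i+1}E)\big).
\]
The square $Q_j(z)-z$ is covered by $W_j$ and its reflection in the diagonal. So, after possibly interchanging the coordinates, $\mu_i$ satisfies the hypothesis of Lemma~\ref{lem:directions} for all $i$ in a set $\mathcal I$ with $|\mathcal I|\ge M/4$. For each $i\in\mathcal I$ we get a set $G_i\subset[-1,1]$ of measure exactly $1/(80M)$ such that for every $\sigma\in G_i$ there is $r\ge R_{i+1}\ge 1$ with
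\begin{equation}\label{eq:tube}
\nu\big\{z'\in Q^i:\ |z_2'-z_2-\sigma(z_1'-z_1)|<r\big\}>Mr.
\end{equation}

Suppose that $\sigma=g_i'(z_1)$ belongs to $G_i$. The function $g_i$ is affine on the projection of $Q^i$, so by~\eqref{eq:gprops} every $z'$ in~\eqref{eq:tube} satisfies $|h(z')-h(z)|<r+2R_{i+1}\le3r$. These points, which include $z$, lie in at most $6r+2\le8r$ consecutive strips of $Q_H(z)$. Hence $z$ lies in a rich run.

It remains to estimate the probability that $g_i'(z_1)\in G_i$ for some $i\in\mathcal I$. The sums $\Sigma_i=\sum_{l=1}^i(-1)^{\lfloor z_1/R_l\rfloor}\xi_l$ form a random walk with steps uniform on $[-\delta,\delta]$, independent of $\omega$. By Kolmogorov's inequality, the event $\mathcal E=\{\max_i|\Sigma_i|\le1/\lambda\}$ has probability at least $1-\lambda^2M\delta^2/3=2/3$. On $\mathcal E$ we have $g_i'(z_1)=\omega+\Sigma_i$ and $G_i-\Sigma_i\subset[-2,2]$. Therefore the random variable
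\[
Z=\big|\{i\in\mathcal I:\ \omega+\Sigma_i\in G_i\}\big|\qquad\text{satisfies}\qquad\E[Z\1_{\mathcal E}]\ge\frac23\cdot\frac M4\cdot\frac1{320M}\gtrsim1.
\]
The density of $\omega+\Sigma_i$ is at most $1/4$. For $l>i$, the increment $\Sigma_l-\Sigma_i$ is independent of $\omega+\Sigma_i$, and as a sum of $l-i$ independent uniform variables it has density $O(1/(\delta\sqrt{l-i}))$. Hence
\[
\E Z^2\lesssim1+\sum_{0\le i<l<M}\frac1{M^2\delta\sqrt{l-i}}\lesssim1+\frac1{\delta\sqrt M}\lesssim\lambda.
\]
By Cauchy--Schwarz, $\Pr[\mathcal E\cap\{Z>0\}]\gtrsim1/\lambda$, which proves~\eqref{eq:goal}.
\end{proof}

To prove the proposition, we spread the length of a spanning tree over its vertices, following Bird's rule~\cite{Bir76} at each scale. Assume that $C\ne\emptyset$. Let $\NN_0=C$, and let $\NN_{k+1}$ be a maximal subset of $\NN_k$ with mutual distances at least $\lambda^{k+1}$. Among the maps $z\mapsto z^*$ from $\NN_k\setminus\NN_{k+1}$ to $\NN_k$ whose iterates lead every point into $\NN_{k+1}$, choose one that minimizes $\sum_z|z-z^*|$. Let $\nu_k$ be the measure that gives each $z\in\NN_k\setminus\NN_{k+1}$ the mass $|z-z^*|$. Since $\NN_k$ is a single point once $\lambda^k>\Delta$,
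\begin{equation}\label{eq:mstsum}
\MST(C)\le\sum_{1\le\lambda^k\le\Delta}\nu_k(C).
\end{equation}

Every nonempty $U\subset\NN_k$ satisfies $\nu_k(U)\le\MST(U)+\lambda^{k+1}$. Indeed, delete the edges $zz^*$ with $z\in U$, and add a minimal spanning tree of $U$ together with an edge of length at most $\lambda^{k+1}$ from $U$ to $\NN_{k+1}$. Every point of $\NN_k$ is still connected to $\NN_{k+1}$, so by minimality the total length has not decreased.

Rescale both space and mass by $\lambda^{-k}$. The set $\NN_k$ becomes $1$-separated. A cell lies within distance $1$ of a curve of length $O(\lambda)$, so a $1$-separated subset of a cell has a spanning tree of length $O(\lambda)$. Thus Lemma~\ref{lem:mass} applies to the rescaled $\nu_k$, and it gives
\[
\nu_k(C)\lesssim\Theta_{sk}(C)+
\begin{cases}
\frac1H\sum_{j=sk+1}^{sk+H}2^jN_j(C)&\text{if }2^H\lambda^k\le\Delta,\\
M\Delta&\text{if }\lambda^k\le\Delta<2^H\lambda^k.
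\end{cases}
\]
In the first case every index $j$ has $2^j\le\Delta$, and it occurs for $O(H/s)$ values of $k$. So these sums add up to $O(\sum_{1\le 2^j\le\Delta}2^jN_j(C)/s)$. The second case occurs at most $H$ times, and $HM\lesssim M^3$. Substitution into~\eqref{eq:mstsum} completes the proof.\qed

\subsection{The embedding}
Cut $\Z_n$ into two arcs of at most $\lceil n/2\rceil$ points each. This cuts $\Z_n^2$ into four boxes $V_1,\ldots,V_4$, which we identify isometrically with boxes in $\Z^2$. For $C\subset\Z_n^2$ put $\overline\Theta_j(C)=\sum_{i=1}^4\Theta_j(C\cap V_i)$.

Below, $j$ ranges over the integers with $1\le2^j\le n$. Cut $\Z_n$ into $\lceil n/2^j\rceil$ arcs of at most $2^j$ points, form the product partition of $\Z_n^2$, and translate it uniformly at random. Let $\PP_j(x)$ be the part that contains $x$. The parts have diameter less than $2^{j+1}$, and a set of diameter $r$ meets more than one part with probability $O(r/2^j)$.

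For $\mathbf x=(A,x)$ and $\mathbf y=(B,y)$ in $\Z_2\wr\Z_n^2$ define
\begin{gather*}
C_j=\big(A\setminus\PP_j(x)\big)\triangle\big(B\setminus\PP_j(y)\big),\qquad\pi_j=\Pr\big[\PP_j(x)\ne\PP_j(y)\text{ or }C_j\ne\emptyset\big],\\
\mathsf K(\mathbf x,\mathbf y)=M^3\Big(\1_{\{\mathbf x\ne\mathbf y\}}+\sum_j2^j\pi_j^p\Big)+\sum_j\E\,\overline\Theta_j(C_j).
\end{gather*}

We first realize $\mathsf K$ in $L_q$. Call a kernel \emph{Hilbertian} if it has the form $\|\phi(\mathbf x)-\phi(\mathbf y)\|_2^2$. Kernels of the form $\1_{\{u(\mathbf x)\ne u(\mathbf y)\}}$ are Hilbertian, and so are their nonnegative combinations. This applies to $\1_{\{\mathbf x\ne\mathbf y\}}$ and to $\pi_j$. Once all random choices are fixed, it also applies to the indicator that $C_j$ meets a given set, and hence to each count $t_S(2^{-j}(C_j\cap V_i))$. Next,
\[
\Psi(x)^{1/p}\asymp(M+x)^{1/p}-M^{1/p}.
\]
The right hand side is a Bernstein function that vanishes at $0$, so composition with it preserves Hilbertian kernels~\cite{Sch38}. An indicator equals its own $p$th power, and each expectation in $\mathsf K$ is an average of finitely many distinct kernels. Thus $\mathsf K$ is within a factor $O(1)$ of a finite sum of $p$th powers of Hilbertian kernels. As $q=2p$ and $\ell_q(\ell_2)$ embeds isometrically into $L_q$, there is $F:\Z_2\wr\Z_n^2\to L_q$ with $\|F(\mathbf x)-F(\mathbf y)\|_q^q\asymp\mathsf K(\mathbf x,\mathbf y)$.

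Now let $\mathbf x\ne\mathbf y$, and write $C=A\triangle B$ and $\Delta=\max\{1,\diam(C\cup\{x,y\})\}\le n$. (This diameter is the shortcut semimetric of~\cite{GRR}.) Tours and spanning trees have comparable lengths, so
\begin{equation}\label{eq:dmst}
d(\mathbf x,\mathbf y)\asymp\Delta+\sum_{i=1}^4\MST(C\cap V_i).
\end{equation}
The number $\pi_j$ is the probability that $C\cup\{x,y\}$ meets more than one part. Hence $\pi_j=1$ if $2^{j+1}\le\Delta$, and always $\pi_j\lesssim\min\{1,\Delta/2^j\}$. Since $p>1$, the first summand of $\mathsf K$ has order $M^3\Delta$.

The sets $C_j$ and $C$ agree outside $\PP_j(x)\cup\PP_j(y)$. By~\eqref{eq:basic} and~\eqref{eq:small}, this implies $\overline\Theta_j(C_j)+2^j\asymp\overline\Theta_j(C)+2^j$. If $2^j>\Delta$, then $C_j$ is covered by three sets of diameter at most $2^{j+1}$, and it is nonempty with probability $O(\Delta/2^j)$. In that case $\E\,\overline\Theta_j(C_j)\lesssim(s^{-1}+\1_{\{s\mid j\}})\Delta$. Altogether,
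\[
M^3\Delta+\sum_{2^j\le\Delta}\overline\Theta_j(C)\lesssim\mathsf K(\mathbf x,\mathbf y)\lesssim\Big(M^3+\frac{\log n}s\Big)\Delta+\sum_{2^j\le\Delta}\overline\Theta_j(C).
\]
Apply Propositions~\ref{prop:upper} and~\ref{prop:lower} to each $C\cap V_i$, taking $L\lesssim n^2$ to be the right hand side of~\eqref{eq:dmst}. This gives
\[
d(\mathbf x,\mathbf y)\lesssim\mathsf K(\mathbf x,\mathbf y)\lesssim\Big(\frac{\log n}s+2^{8as}\Big)d(\mathbf x,\mathbf y).
\]
For $s=\max\{1,\lfloor(\log_2\log n)/(16a)\rfloor\}$, the factor in parentheses is $O(\log n/\log\log n)$, as required.\qed

\section{Proof of the lower bound in Theorem~\ref{thm:main} when $\theta\ne1/q$}\label{sec:noncritical}

Again $p=q/2$, and implicit constants may now depend on $q$ and $\theta$. We may assume that $n$ is large. Put
\[
N=2^K,\qquad m=N^{\lceil2/|\theta-1/q|\rceil},
\]
where $K$ is the largest integer with $8mN\le n$. Then $K\asymp\log n$ and $m\ge N$.

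\subsection{Two random walks}
Let $V=\{0,\ldots,N-1\}^2$ and $\Gamma=\Z_2^V$. We use two measures on $\Gamma$. The first, $\fb$, is the law of the indicator of a uniformly random subset of a random cross in $V$, where the cross is the union of the row and the column through a uniformly random point. The second is $\fa=\sum_{j=1}^K2^{-j}\fa_j$, where $\fa_j$ is the law of the indicator of the intersection of $V$ with a uniformly random coset of $2^{K-j}\Z^2$. We say that such an indicator has \emph{type} $j$. Both measures have total mass at most $1$.

Write $c^{(i)}\in\Gamma^m$ for the vector with $c\in\Gamma$ in coordinate $i$ and $0$ elsewhere. For $x\in\Gamma^m$ define
\[
\iota(x)=\bigcup_{i,l=1}^m\big(\supp x_i+2N(l-1,i-1)\big)\subset[0,n/4]^2,\qquad|x|=\frac{\T(\iota(x))}{mN}.
\]
Thus $x_i$ is repeated $m$ times along the $i$th row of an array of squares. We have $\iota(x)\triangle\iota(y)=\iota(x-y)$, and $|\cdot|$ is subadditive. Also, $|c^{(i)}|\lesssim N$ for every $c$, and $|c^{(i)}|\lesssim1$ if $c$ is supported on a cross. If $x_i$ has type $j_i$ for all $i$ in a set $I$, then $|x|\ge\sum_{i\in I}2^{j_i}$ by~\eqref{eq:nn}, whatever the other coordinates are.

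It suffices to show that if $f:\Gamma^m\to L_q$ satisfies $|x-y|^\theta\le\|f(x)-f(y)\|_q\le D|x-y|^\theta$ for all $x,y$, then $D\gtrsim K^\theta$. We view $L_q$-valued functions on $\Gamma^m$ as real functions of a uniformly random $x\in\Gamma^m$ and of the variable of $L_q$. The latter variable is suppressed, and from now on norms are taken in both. For a random $\zeta\in\Gamma^m$ write
\[
\delta_\zeta(g)=\big(\E_\zeta\|g(\cdot+\zeta)-g\|_q^q\big)^{1/q}.
\]
This seminorm is at most $2\|g\|_q$, and it does not increase when $g$ is replaced by an average of its translates.

Let $a_t$ be the continuous-time random walk on $\Gamma^m$ that starts at $0$ and jumps by $c^{(i)}$ at rate $\fa(\{c\})$, for every $c$ and $i$. Let $P_t^\fa g=\E\, g(\cdot+a_t)$ be its semigroup. Define $b_t$ and $P_t^\fb$ in the same way from $\fb$. The numbers of jumps are Poisson, so subadditivity gives
\begin{equation}\label{eq:cheap}
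\delta_{b_t}(f)\lesssim D(mt)^\theta\quad\text{for }t\ge1,\qquad\text{and}\qquad\delta_{a_{1/N}}(f)\lesssim Dm^\theta.
\end{equation}
Let $Y_i=2^j$ if coordinate $i$ of the walk $a_t$ makes exactly one jump during $[0,1]$ and that jump has type $j$, and let $Y_i=0$ otherwise. The $Y_i$ are independent, $\E Y_i\ge K/e$, and $\E Y_i^2\le2N\le2m$. Since $|a_1|\ge\sum_iY_i$, the Paley--Zygmund inequality gives $\delta_{a_1}(f)\gtrsim(mK)^\theta$. It is therefore enough to prove
\begin{equation}\label{eq:target}
\delta_{a_1}(f)\lesssim Dm^\theta.
\end{equation}

Define
\[
\V_i^\fa g(x)=\int|g(x+c^{(i)})-g(x)|^2\ud\fa(c),\qquad\V^\fa g=\sum_{i=1}^m\V_i^\fa g,
\]
and likewise $\V_i^\fb$ and $\V^\fb$. Let $E_i$ denote averaging over $x_i$. The variant of~\cite[Proposition~1.4]{ACCNNW} that we need is
\begin{equation}\label{eq:cross}
E_i\V_i^\fa g\le8E_i\V_i^\fb g.
\end{equation}
It has the same proof. By Parseval it suffices to consider the character $\chi_S$ of $\Gamma$ indexed by $S\subset V$. One of the two coordinate projections of $S$ has at least $\sqrt{|S|}$ elements, so
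\[
\int(1-\chi_S)\ud\fa\le2\sum_{j=1}^K2^{-j}\min\Big\{1,\frac{4^j|S|}{N^2}\Big\}\le\frac{8\sqrt{|S|}}N\le8\Pr[\text{the cross meets }S]=8\int(1-\chi_S)\ud\fb.
\]

\subsection{Proof of~\eqref{eq:target} when $\theta<1/q$}
Write $P_t=P_t^\fb$, and let $\phi(u)=|u|^{p-1}u$ be the Mazur map. We use the standard numerical inequalities
\begin{equation}\label{eq:mazur}
\forall u,v\in\R,\qquad|u-v|^q\lesssim|\phi(u)-\phi(v)|^2\lesssim(u-v)\big(|u|^{q-2}u-|v|^{q-2}v\big),
\end{equation}
the second of which is that of Stroock and Varopoulos. Every $h$ satisfies $\E\|h(\cdot+a_1)-h\|_2^2\le\|\V^\fa h\|_1$, because on characters this is the inequality $1-e^{-u}\le u$. Apply this to $h=\phi(P_tg)$. By~\eqref{eq:cross}, \eqref{eq:mazur} and the symmetry of the jumps,
\[
\delta_{a_1}(P_tg)^q\lesssim\|\V^\fa h\|_1\le8\|\V^\fb h\|_1\lesssim-\frac{\mathrm d}{\mathrm dt}\|P_tg\|_q^q.
\]
The left hand side is nonincreasing in $t$, so integration gives $\delta_{a_1}(P_tg)\lesssim t^{-1/q}\|g\|_q$ for every $g$. In particular, $\delta_{a_1}(P_tf)\to0$ as $t\to\infty$. Moreover, $P_{2t}f-P_{4t}f=P_{2t}(f-P_{2t}f)$ and $\|f-P_{2t}f\|_q\le\delta_{b_{2t}}(f)$. Hence, by~\eqref{eq:cheap},
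\[
\delta_{a_1}(f)\le2\|f-P_2f\|_q+\sum_{t\in\{1,2,4,\ldots\}}\delta_{a_1}(P_{2t}f-P_{4t}f)\lesssim Dm^\theta\sum_{l=0}^\infty2^{l(\theta-1/q)}\lesssim Dm^\theta.
\]
This proves~\eqref{eq:target}.\qed

\subsection{Proof of~\eqref{eq:target} when $\theta>1/q$}
We need two general estimates. The first is
\begin{equation}\label{eq:rosenthal}
\delta_{a_1}(g)\lesssim\|\V^\fa g\|_p^{1/2}+\Big(\sum_{i=1}^m\int\|g(\cdot+c^{(i)})-g\|_q^q\ud\fa(c)\Big)^{1/q}.
\end{equation}
It comes from the forward-backward martingale decomposition of Lyons and Zheng, as used in~\cite{NPSS}. Let $\mathcal L$ be the generator of the stationary reversible process $X_t=x+a_t$, and let $J=\int_0^1\mathcal Lg(X_t)\ud t$. Then $g(X_1)-g(X_0)-J$ is the integral of $g(X_{t-}+c^{(i)})-g(X_{t-})$ against the compensated Poisson measure of the jumps. Kunita's inequality~\cite[Theorem~4.4.23]{App} states that for $q\ge 2$ the compensated Poisson integral of a predictable integrand $u$, with intensity $\mu$, has $q$th moment $\lesssim_q\E(\int u^2\ud\mu)^{q/2}+\E\int|u|^q\ud\mu$. By Jensen's inequality and stationarity, the $L_q$ norm of $g(X_1)-g(X_0)-J$ is therefore at most a constant multiple of the right hand side of~\eqref{eq:rosenthal}. By time reversal, $g(X_0)-g(X_1)-J$ has the same norm. Subtracting proves~\eqref{eq:rosenthal}.

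The second estimate is a reverse Poincar\'e inequality (compare~\cite[Section~4.7]{BGL}):
\begin{equation}\label{eq:reverse}
t\|\V^\fa(P_t^\fa g)\|_p\le\delta_{a_t}(g)^2,\qquad t\|\V^\fb(P_t^\fb g)\|_p\le\delta_{b_t}(g)^2.
\end{equation}
Indeed, Jensen's inequality gives $\V^\fa(Pg)\le P\V^\fa g$ whenever $P$ is an average of translations. Differentiating $P_r^\fa((P_{t-r}^\fa g)^2)$ in $r$, we get the pointwise bound
\[
\E|g(\cdot+a_t)-g|^2\ge P_t^\fa(g^2)-(P_t^\fa g)^2=\int_0^tP_r^\fa\V^\fa(P_{t-r}^\fa g)\ud r\ge t\V^\fa(P_t^\fa g).
\]
Now take $L_p$ norms. The same argument applies to $\fb$.

From here on let $g=P_{1/N}^\fa P_1^\fb f$ and $u_i=\V_i^\fa g-8\V_i^\fb g$. By~\eqref{eq:cheap} and~\eqref{eq:reverse},
\begin{equation}\label{eq:gradients}
\|\V^\fb g\|_p\lesssim D^2m^{2\theta},\qquad\Big\|\sum_i|u_i|\Big\|_p\le\|\V^\fa g\|_p+8\|\V^\fb g\|_p\lesssim ND^2m^{2\theta}.
\end{equation}
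Also $\|g(\cdot+c^{(i)})-g\|_q\lesssim DN^\theta$ for all $c$ and $i$. Since $\theta\le1/2$, it follows that $\|u_i\|_p\lesssim ND^2$, and so $\|\max_i|u_i|\|_p\lesssim ND^2m^{2/q}$. By Cauchy--Schwarz,
\begin{equation}\label{eq:square}
\Big\|\Big(\sum_iu_i^2\Big)^{1/2}\Big\|_p\le\Big\|\sum_i|u_i|\Big\|_p^{1/2}\Big\|\max_i|u_i|\Big\|_p^{1/2}\lesssim ND^2m^{\theta+1/q}.
\end{equation}

Inequality~\eqref{eq:cross} says that $E_iu_i\le0$. To exploit it we smooth once more. Let $\eta_1,\ldots,\eta_m$ be Bernoulli variables of mean $1/N$ and let $y_1,\ldots,y_m$ be uniform in $\Gamma$, all independent. Put $\zeta=(\eta_iy_i)_{i=1}^m$ and $Su=\E\,u(\cdot+\zeta)$. Since $|\zeta|\lesssim N\sum_i\eta_i$, we have $\delta_\zeta(f)\lesssim Dm^\theta$. Together with~\eqref{eq:cheap}, this yields
\begin{equation}\label{eq:approx}
\|f-Sg\|_q\lesssim Dm^\theta.
\end{equation}
From $S=\prod_i((1-\frac1N)I+\frac1NE_i)$ we obtain the identity
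\[
S(u-E_iu)=\E\big[(1-N\eta_i)u(\cdot+\zeta)\big],
\]
a block version of a formula of Ivanisvili, van Handel and Volberg~\cite{IVV}. The variables $1-N\eta_i$ are independent, centered and bounded by $N$. Jensen's inequality, translation invariance and the Marcinkiewicz--Zygmund inequality now give
\[
\Big\|S\sum_i(u_i-E_iu_i)\Big\|_p\le\Big(\E\Big\|\sum_i(1-N\eta_i)u_i\Big\|_p^p\Big)^{1/p}\lesssim N\Big\|\Big(\sum_iu_i^2\Big)^{1/2}\Big\|_p\lesssim D^2m^{2\theta}.
\]
The last step uses~\eqref{eq:square} and $N^2m^{1/q}\le m^\theta$, which holds by the choice of $m$. Pointwise,
\[
0\le\V^\fa(Sg)\le S\V^\fa g\le8S\V^\fb g+S\sum_i(u_i-E_iu_i),
\]
so $\|\V^\fa(Sg)\|_p\lesssim D^2m^{2\theta}$ by~\eqref{eq:gradients}. Applying~\eqref{eq:rosenthal} to $Sg$, we conclude that
\[
\delta_{a_1}(Sg)\lesssim Dm^\theta+DN^\theta m^{1/q}\lesssim Dm^\theta.
\]
With~\eqref{eq:approx}, this proves~\eqref{eq:target} and completes the proof of Theorem~\ref{thm:main}.\qed

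\end{document}
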